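\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ran}{Ran}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\bE}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\bH}{\mathbf H}
\newcommand{\fh}{\mathfrak h}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}

\begin{document}
\title{An eigensystem approach to many-body localization with a mobile impurity}
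\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove many-body localization for the strongly disordered Hubbard chain with one down-spin electron and any density of up-spin electrons, when the two spin directions see independent potentials. The estimates hold for all states and all times, and require no hypothesis on level spacings. The proof carries the multi-particle eigensystem multi-scale analysis of Bringmann and Mendelson over to Hilbert spaces of exponentially large dimension.
\end{abstract}
\maketitle

\section{Introduction}

\emph{Many-body localization} \cite{BAA06} is the failure of an interacting, disordered quantum system to forget its initial state. Its mathematical difficulty is governed by the number of states available in a box of length $L$. It is useful to separate three settings:
\begin{enumerate}[(i)]
\item systems at zero density, where this number is polynomial in $L$,
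\item systems at positive density, where it is exponential in $L$,
\item and systems at positive density in which all interactions are carried by one mobile impurity.
\end{enumerate}

\subsection{Zero density}
For a fixed number of particles in a strong random potential, localization is due to Aizenman and Warzel \cite{AW09} and to Chulaevsky and Suhov \cite{CS09}. Bringmann and Mendelson \cite{BM20} gave another proof on $\bZ$ by extending the \emph{eigensystem multi-scale analysis} of Elgart and Klein \cite{EK16}. Two features of their argument are our starting point. First, the induction hypothesis concerns all eigenvectors of a box at once. Second, following \cite{C12}, their Wegner estimate only separates states which put different numbers of particles into some region, and it does so by varying the potential there. Every other degeneracy is tolerated.

Fixing the total energy also leads to zero density. Elgart and Klein \cite{EK26} treat the random XXZ chain in fixed energy intervals. Closest to our model is the work of Mavi and Schenker \cite{MS18}, who localize a particle coupled to an oscillator at every site, in finitely many low-lying bands. In these results, the admissible parameters depend on the particle number or on the energy.

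\subsection{Positive density}
Here, a resonant region contains exponentially many levels and may act as a bath for its surroundings \cite{DH17}. Imbrie's proof of localization for spin chains \cite{I16} assumes a bound on level attraction. Without that assumption, De Roeck, Giacomin, Huveneers, and Pro\'sniak \cite{DGHP24} exclude normal heat conduction, and De Roeck and Hannani \cite{DH25} prove localization for the quantum sun model, in which spins interact through a small bath at a fixed location. A recent survey is \cite{H26}.

\subsection{A mobile impurity}
Can one mobile particle destroy an Anderson insulator of positive density? The particle may exchange energy with every electron that it passes, so that the bath is free to move. This question is a form of the proximity effect of \cite{N15}. Krause et al.\ \cite{KPBAF21} argue that the answer is yes at weak disorder, and numerical studies of a related model at strong coupling have reached opposite conclusions \cite{BMKAS22,SCLZ23}. To our knowledge, no theorem was available at positive density.

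On a finite interval $\Lambda\subset\bZ$, we consider the Hubbard Hamiltonian
\begin{equation}\label{eq:hubbard}
\bH_\Lambda=-\gamma\sum_{x,\alpha}\big(c^*_{x\alpha}c_{x+1,\alpha}+c^*_{x+1,\alpha}c_{x\alpha}\big)+\sum_{x,\alpha}V^\alpha_x n_{x\alpha}+U\sum_x n_{x\up}n_{x\dn},
\end{equation}
where $\alpha\in\{\up,\dn\}$ and $n_{x\alpha}=c^*_{x\alpha}c_{x\alpha}$. The impurity is a single down-spin electron, and the number of up-spin electrons is unrestricted.

\begin{assumption}\label{ass:V}
All values of the random potentials are independent and have the same bounded, compactly supported density $\rho$.
\end{assumption}

We write $B(u,L)=\bZ\cap[u-L,u+L]$, and $1_S$ for the projection onto the states with the impurity in $S$. We set $n_{u\alpha}(t)=e^{it\bH_\Lambda}n_{u\alpha}e^{-it\bH_\Lambda}$ and $\bar n_{u\alpha}=\lim_{T\to\infty}T^{-1}\int_0^Tn_{u\alpha}(t)\,dt$.

\begin{theorem}[Many-body localization]\label{thm:hubbard}
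Let $U\in\bR$, $m>0$, and $\zeta\in(0,1)$. There are $\gamma_0>0$ and $L_*$, depending only on $U,m,\zeta,\rho$, with the following property. For all $0<\gamma\leq\gamma_0$, all $\Lambda$, all $u\in\Lambda$, and all $L\geq L_*$, it holds with probability at least $1-e^{-L^\zeta}$ that
\begin{enumerate}[(i)]
\item $\sup_{|f|\leq1}\|1_{\Lambda\setminus B(u,L)}f(\bH_\Lambda)1_u\|\leq e^{-mL}$,
\item each of the conserved quantities $\bar n_{u\up}$ and $\bar n_{u\dn}$ is within $e^{-mL}$ of an operator supported in $B(u,L)$.
\end{enumerate}
Furthermore, for both spin directions,
\begin{equation}\label{eq:frozen}
\lim_{\gamma\to0}\ \sup_{\Lambda,u}\ \bE\sup_{t\in\bR}\|n_{u\alpha}(t)-n_{u\alpha}\|=0 .
\end{equation}
All norms are operator norms on the sector $N_\dn=1$.
\end{theorem}

Taking $f(\lambda)=e^{-it\lambda}$ in (i) shows that the impurity never leaves, whatever the state of the other electrons. By (ii) and \eqref{eq:frozen}, it does not thermalize them either.

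We deduce Theorem \ref{thm:hubbard} from a result in which the medium need not be disordered. Let $1\leq q_0\leq q$ and $q\geq2$. On $\ell^2(\Lambda;\bC^{q_0})\otimes\bigotimes_{y\in\Lambda}\bC^q$, consider
\begin{equation}\label{eq:H}
H=\sum_{x\in\Lambda}V_x1_x+\sum_{y\in\Lambda}h_y+\sum_{X\subseteq\Lambda}\Phi_X .
\end{equation}
\begin{itemize}
\item The potential $V$ satisfies Assumption \ref{ass:V}.
\item Each $h_y$ is an arbitrary Hermitian operator on the $y$-th copy of $\bC^q$, which we call a spin.
\item The last sum runs over intervals. Each $\Phi_X=1_X\Phi_X1_X$ is Hermitian and acts trivially on the spins outside $X$. These terms include the hopping of the impurity.
\end{itemize}
We call $(h,\Phi)$ the \emph{medium}. Given $\varepsilon>0$, an interval $X$ is \emph{defective} if $\diam X\geq1$ and $\|\Phi_X\|>\varepsilon^{\diam X}$.

\begin{assumption}\label{ass:medium}
The medium, which may be random, is independent of $V$, and $\|\Phi_X\|\leq A$ for all $X$. For any pairwise disjoint intervals $X_1,\dots,X_n$,
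\[
\bP(X_1,\dots,X_n\text{ are all defective})\leq\varepsilon^{\sum_i\diam X_i}.
\]
\end{assumption}

\begin{theorem}[Localization of the impurity]\label{thm:main}
Let $A,m>0$ and $\zeta\in(0,1)$. There are $\varepsilon>0$ and $L_*$, depending only on $q,A,m,\zeta,\rho$, such that Assumption \ref{ass:medium} implies, for all $\Lambda$, $u\in\Lambda$, and $L\geq L_*$, that\[
\bP\Big(\sup_{|f|\leq1}\|1_{\Lambda\setminus B(u,L)}f(H)1_u\|\leq e^{-mL}\Big)\geq1-e^{-L^\zeta}.
\]
\end{theorem}

\begin{remark}
At small hopping, Theorem \ref{thm:main} covers the Kondo chain with one conduction electron, for any exchange coupling and any state of the spins. It also covers the Holstein chain at all energies if the oscillators are truncated to finitely many levels.
\end{remark}

\begin{remark}
We treat one impurity in one dimension, and the impurity must have a random potential of its own. Thus, the disorder-free impurity of \cite{BMKAS22,SCLZ23} is not covered. Some asymmetry between the spin directions in \eqref{eq:hubbard} is needed: if $V^\up=V^\dn$, lowering the total spin of the filled up-spin band gives an eigenvector in which the impurity is spread uniformly over $\Lambda$.
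\end{remark}

As in \cite{BM20}, we propagate a statement about whole eigensystems, and we only separate states with different occupation numbers. The new obstacle is that each Wegner estimate costs a factor $e^{CL}$. A decay rate handed from one scale to the next would then lose a constant at every step. We therefore never hand it on. The induction hypothesis is used only to show that the impurity does not flip distant spins. The decay at the next scale is regenerated from the bare hopping, by a fractional moment expansion in the spirit of \cite{AM93,ASFH01} in which the entropy cost per site does not depend on the scale (Proposition \ref{prop:fm}). This takes the place of the induction on the number of particles. Surrounding bad regions by buffers of proportional length is familiar from \cite{I16}, and time averages were proposed as local conserved quantities in \cite{CKVA15}.

\subsection{Notation}
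We put $\tau=(1+\zeta)/2$, fix an integer $K$ with $K^{1-\tau}\geq10^5$, and set
\begin{equation}\label{eq:parameters}
\kappa=3\log(2q),\quad a=40\kappa+20Km,\quad b=10^3Ka,\quad M=b^2,\quad s=\frac1{100b}.
\end{equation}
Next, $L_0$ is a multiple of $16$ which is large in terms of these numbers, $\rho$, and $A$. Finally, $\varepsilon$ is small in terms of everything else. For $k\geq0$, let
\[
L_k=K^kL_0,\qquad w_k=e^{-aL_k},\qquad\text{and put } L_{-1}=0.
\]

For an interval $J\subseteq\Lambda$, let $H_J$ be the operator on $\Ran1_J$ obtained from \eqref{eq:H} by keeping only those $\Phi_X$ with $X\subseteq J$. Let $G_J(z)=(H_J-z)^{-1}$. For $J\subseteq J'$, we collect the discarded terms in
\[
\Gamma_{J,J'}=\sum_{X\subseteq J',\ X\not\subseteq J}\Phi_X .
\]
A \emph{configuration} $\xi=(x,\sigma)$ consists of the position $x$ of the impurity and a list $\sigma$, which specifies its internal state and one vector from a fixed eigenbasis of each $h_y$. The corresponding unit vector is $\delta_\xi$.

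The operator $H_J$ does not change the spins outside $J$. Once they are fixed, it equals a constant plus the operator $H_J^0$ in which these spins are deleted. If $\diam J\leq2L$ and $L\geq2$, then $H^0_J$ acts on a space of dimension
\begin{equation}\label{eq:dim}
q_0|J|q^{|J|}\leq e^{\kappa L}.
\end{equation}
We write $\bP_V$ and $\bE_V$ for probability and expectation with the medium held fixed.

\section{Many-body Wegner estimates}

For Hermitian matrices $W,\chi$ and $w\geq0$, let $\osc(W,\chi,w)$ be the supremum of
\[
\langle\varphi',\chi\varphi'\rangle-\langle\varphi,\chi\varphi\rangle
\]
over all intervals $I\subset\bR$ of length at most $w$ and all unit vectors $\varphi,\varphi'\in\Ran1_I(W)$. If this number is small, then states with different values of $\chi$ are not resonant. This is our form of the spectral separation in \cite{BM20}. It says nothing about the spacing of the eigenvalues.

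\begin{proposition}[Wegner estimates]\label{prop:wegner}
Let $W$ be a Hermitian $n\times n$ matrix, let $P$ be an orthogonal projection, and let $W_t=W+tP$, where $t$ has density $\rho$. For every interval $I$ and every $w>0$,
\[
\bE\tr\big(P1_I(W_t)\big)\leq\|\rho\|_\infty n|I|,\qquad
\bE\osc(W_t,P,w)\leq(\|\rho\|_\infty n^2+2)\sqrt w .
\]
\end{proposition}

The first bound is Wegner's argument \cite{W81}. The second uses concavity in a random coupling, a device known from the study of random fields \cite{AWe90}.

\begin{proof}
The ordered eigenvalues $\lambda_i(t)$ are Lipschitz and non-decreasing. For almost every $t$, we have $\tr(P1_I(W_t))=\sum_i\lambda_i'(t)1_I(\lambda_i(t))$. Integration gives the first bound.

The sum $S_i(t)$ of the $i$ lowest eigenvalues is the minimum of $\tr(\Pi W_t)$ over projections $\Pi$ of rank $i$. It is therefore concave, with slope in $[0,n]$. Hence,
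\[
\theta_i(t)=2S_i(t)-S_i(t+\sqrt w)-S_i(t-\sqrt w)
\]
is non-negative and $\int\theta_i\,dt\leq nw$. Let $|I|\leq w$, let $\varphi,\varphi'\in\Ran1_I(W_t)$ be unit vectors, and let $\Pi_0$, of rank $i-1$, project onto the eigenvectors below $I$. We test $S_i(t+\sqrt w)$ with $\Pi_0+|\varphi\rangle\langle\varphi|$ and $S_i(t-\sqrt w)$ with $\Pi_0+|\varphi'\rangle\langle\varphi'|$. Both projections satisfy $\tr(\Pi W_t)\leq S_i(t)+w$, so that
\[
\sqrt w\,\big(\langle\varphi',P\varphi'\rangle-\langle\varphi,P\varphi\rangle\big)\leq\theta_i(t)+2w .
\]
Bounding $\theta_i$ by $\theta_1+\dots+\theta_n$ and taking expectations gives the second bound.
\end{proof}

We define $\osc(J,w)=\sum_{x\in J}\osc(H^0_J,1_x,w)$, which dominates $\osc(H_J^0,1_S,w)$ for all $S\subseteq J$. Let $\diam J\leq2L$ and $L\geq L_0$. By applying Proposition \ref{prop:wegner} to each $V_x$ and using \eqref{eq:dim}, we obtain for $z\in\bC$ and $\eta,w>0$ that
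\begin{align}
\bP_V\big(\dist(z,\spec H^0_J)<\eta\big)&\leq e^{3\kappa L}\eta,\label{eq:wegner1}\\
\bE_V\osc(J,w)&\leq e^{4\kappa L}\sqrt w.\label{eq:wegner2}
\end{align}

\section{Preparations}

This section is deterministic.

\subsection{Localizing intervals}

\begin{definition}[$k$-localizing]\label{def:loc}
An interval $J\subseteq\Lambda$ with $\diam J\leq2L_k$ is called $k$-localizing if
\begin{enumerate}
\item[(L1)] $J$ contains no defective interval of diameter at least $L_{k-1}/2$,
\item[(L2)] $\osc(J,w_k)\leq w_k^{1/4}$,
\item[(L3)] $\|1_yf(H_J)1_x\|\leq e^{-ML_k}$ whenever $|f|\leq1$, $x,y\in J$, and $|x-y|\geq L_k/4$.
\end{enumerate}
\end{definition}

In (L3), one may equivalently use $H_J^0$. For a fixed medium, all three conditions depend only on the potential in $J$.

\begin{lemma}\label{lem:leak}
Let $J'$ be an interval with $\diam J'\leq2L_{k+1}$ which satisfies (L1) at scale $k+1$. Let $u\in J'$, and assume that $J=J'\cap B(u,L_k)$ is $k$-localizing. With $S=J\cap B(u,L_k/4)$, we have for $|f|\leq1$ and $t\in\bR$ that
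\begin{align}
\|\Gamma_{J,J'}f(H_J)1_S\|&\leq e^{-(M-1)L_k},\label{eq:leak}\\
\|(e^{itH_{J'}}-e^{itH_J})1_S\|&\leq|t|e^{-(M-1)L_k}.\label{eq:duhamel}
\end{align}
\end{lemma}

\begin{proof}
There are at most $(2L_{k+1}+1)^2$ terms $\Phi_X$ in $\Gamma_{J,J'}$, and each $X$ contains a site outside $B(u,L_k)$. If $X$ meets $B(u,L_k/2)$, then $\diam X\geq L_k/2$ and $\|\Phi_X\|\leq\varepsilon^{L_k/2}\leq e^{-ML_k}$. Otherwise, $\dist(X,S)\geq L_k/4$, and (L3) gives $\|\Phi_Xf(H_J)1_S\|\leq A|J|^2e^{-ML_k}$. This proves \eqref{eq:leak}, and \eqref{eq:duhamel} follows from Duhamel's formula.
\end{proof}

\subsection{From resolvents to eigenvectors}

The next lemma upgrades decay away from the spectrum to decay at all energies.

\begin{lemma}\label{lem:eigen}
Let $\diam J\leq2L_k$, let $J$ satisfy (L2), and put $\delta=w_k^2$. Assume that
\begin{equation}\label{eq:resolvent}
\|1_y(H^0_J-z)^{-1}1_x\|\leq e^{-2ML_k}
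\end{equation}
whenever $|x-y|\geq L_k/8$ and $\delta\leq\dist(z,\spec H^0_J)\leq1$. Then $J$ satisfies (L3).
\end{lemma}

\begin{proof}
Cut the spectrum of $H^0_J$ at all gaps of length at least $2\delta$. By \eqref{eq:dim}, there are at most $e^{\kappa L_k}$ clusters, each of diameter at most $w_k$. Let $P$ be the spectral projection of one cluster. Integrating the resolvent along the curve at distance $\delta$ from the convex hull of the cluster, we obtain
\begin{equation}\label{eq:cluster}
\|1_yP1_x\|\leq e^{-2ML_k}\qquad\text{for }|x-y|\geq L_k/8 .
\end{equation}
Now let $|x-y|\geq L_k/4$. We claim that
\begin{equation}\label{eq:min}
\min\big(\|P1_x\|,\|P1_y\|\big)\leq3|J|e^{-2ML_k}.
\end{equation}
Suppose not, and let $S=\{v\in J\colon|v-x|<L_k/8\}$. Apply $P1_x$ to a unit vector on which it attains its norm, and normalize. By \eqref{eq:cluster}, this gives a unit vector $\varphi\in\Ran P$ with $\|1_{J\setminus S}\varphi\|\leq1/3$. In the same way, $P1_y$ gives a unit vector $\varphi'\in\Ran P$ with $\|1_S\varphi'\|\leq1/3$. Then $\osc(J,w_k)\geq7/9$, which contradicts (L2).

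Finally, $\|1_yf(H^0_J)1_x\|\leq\sum_P\|1_yP\|\,\|P1_x\|$, so that (L3) follows from \eqref{eq:min}.
\end{proof}

\subsection{Time averages}

\begin{lemma}\label{lem:average}
Let $W,\chi$ be Hermitian $n\times n$ matrices with $\|\chi\|\leq1$. Let $\chi^T=T^{-1}\int_0^Te^{itW}\chi e^{-itW}dt$ and $\chi^\infty=\lim_{T\to\infty}\chi^T$. If $T\geq w^{-2}$, then
\[
\|\chi^T-\chi^\infty\|\leq n\big(\osc(W,\chi,w)+2w\big).
\]
\end{lemma}

\begin{proof}
Consider the entry of $\chi^T-\chi^\infty$ between orthonormal eigenvectors with eigenvalues $\lambda,\lambda'$. It vanishes if $\lambda=\lambda'$. If $0<|\lambda-\lambda'|\leq w$, its modulus is at most $\osc(W,\chi,w)$, because the compression of $\chi$ to the span of the two vectors is that close to a scalar. Otherwise, its modulus is at most $2/(Tw)$.
\end{proof}

\section{Initial step}

\begin{proposition}\label{prop:initial}
If $\diam J\leq2L_0$ and $J$ satisfies (L1) and (L2) at scale $0$, then $J$ is $0$-localizing.
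\end{proposition}

\begin{proof}
Since $J$ contains no defective interval, $\|[H_J^0,1_x]\|\leq2|J|^2\varepsilon$. For $y\neq x$ and $G=(H^0_J-z)^{-1}$, we have $1_yG1_x=-1_yG[H^0_J,1_x]G1_x$. Thus, the left side of \eqref{eq:resolvent} is at most $2|J|^2\varepsilon w_0^{-4}$. For small $\varepsilon$, Lemma \ref{lem:eigen} applies.
\end{proof}

\section{Inductive step}

We first bound the resolvent at scale $k\geq1$, with a penalty for the bad regions of lower scales. Let $\beta(J)$ be the number of integers $v\geq\min J$ with the following property: for some $j<k$, the set $J\cap B(v,2L_j)$ contains an interval of diameter at most $2L_j$ which is not $j$-localizing. We put $\beta(\emptyset)=0$.

\begin{proposition}[Fractional moments]\label{prop:fm}
Fix the medium. Let $\diam J\leq2L_k$, and let $J$ satisfy (L1) at scale $k$. For all $z\notin\bR$, all $y\in J$, and all configurations $\xi=(x,\sigma)$ with $x\in J$,
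\begin{equation}\label{eq:fm}
\bE_V\Big[e^{-4b\beta(J)}\,\|1_yG_J(z)\delta_\xi\|^s\Big]\leq e^{bL_0}e^{-b(y-x)}.
\end{equation}
\end{proposition}

\begin{proof}
We keep $k$, $z$, and $y$ fixed and use induction on $|J|$. Note that $y\leq x$ is allowed. Let $\psi=G_J(z)\delta_\xi$.

\subsection*{Step 1: Choice of a scale}
Let $J_i=J\cap B(x,L_i)$ for $0\leq i<k$, and let $J_k=J$. Let $\mathcal H_i$ be spanned by the configurations with the impurity in $J_i$ whose spins outside $J_i$ agree with $\sigma$. This space is invariant under $H_{J_i}$. Let $\mathcal R_i$ be the event that $H_{J_i}|_{\mathcal H_i}$ has an eigenvalue at distance less than $e^{-10bL_i}$ from $z$. It depends only on the potential in $J_i$. By \eqref{eq:wegner1},
\begin{equation}\label{eq:res}
\bP_V(\mathcal R_i)\leq e^{-4bL_i},\qquad
\bE_V\big[1_{\mathcal R_k}\|\psi\|^s\big]\leq\frac{e^{3\kappa L_k}e^{-10(1-s)bL_k}}{1-s}\leq e^{-2bL_k}.
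\end{equation}
Call a scale $i<k$ good if $J_i$ is $i$-localizing and $\mathcal R_i$ does not occur. For $0\leq j\leq k$, let $\mathcal E_j$ be the event that $\mathcal R_k$ does not occur and that $j$ is the least index for which all scales $j\leq i<k$ are good. These events partition the complement of $\mathcal R_k$. In Steps 2 and 3, we work on $\mathcal E_j$ and write $r=L_{j-1}$.

\subsection*{Step 2: Distant spins are not flipped}
By the resolvent identity, $\psi=\sum_{i=j}^k\psi_i$ with $\psi_i\in\mathcal H_i$, where
\[
\psi_j=G_{J_j}\delta_\xi,\qquad\psi_i=-G_{J_i}\Gamma_{J_{i-1},J_i}G_{J_{i-1}}\delta_\xi\quad(i>j).
\]
We have $\|\psi_j\|\leq p_j:=e^{10bL_j}$. For $i>j$, we can write $G_{J_{i-1}}\delta_\xi=e^{10bL_{i-1}}f(H_{J_{i-1}})\delta_\xi$ with $|f|\leq1$. Since $J_{i-1}$ is $(i-1)$-localizing and $J_i$ satisfies (L1) at scale $i$, \eqref{eq:leak} gives
\[
\|\psi_i\|\leq e^{(10bK+10b-M+1)L_{i-1}}\leq p_i:=e^{-ML_{i-1}/2}.
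\]
By \eqref{eq:parameters}, $10bs\leq1$ and $sM/2\geq\kappa K+1$. Therefore,
\begin{equation}\label{eq:Z}
\|\psi\|^s\leq\sum_{i=j}^ke^{\kappa L_i}p_i^s\leq Z_j:=2e^{(\kappa+1)L_j}.
\end{equation}
If $j\geq1$, then $L_j=Kr$ and hence $Z_j\leq e^{br}$.

\subsection*{Step 3: Cutting the interval}
Let $J_+=J\cap(x+r,\infty)$. If $y\leq x+r$, we only record that
\begin{equation}\label{eq:terminal}
\|1_y\psi\|^s\leq Z_je^{br}e^{-b(y-x)}.
\end{equation}
Now let $y>x+r$. From $1_{J_+}(H_J-z)\psi=0$, we obtain
\begin{equation}\label{eq:cut}
1_y\psi=-\sum_X1_yG_{J_+}1_{J_+}\Phi_X\psi,
\end{equation}
where $X\subseteq J$ runs over the intervals containing both $x+r$ and $x+r+1$. At most $D$ of them have diameter $D$.

Such an $X$ is not defective if $D\geq r/2$. Indeed, let $i\in[j,k]$ be maximal with $D\geq L_{i-1}/2$. Either $i=k$, or $D<L_i/2$ and $X\subseteq B(x,L_i)$. In both cases $X\subseteq J_i$, and $J_i$ satisfies (L1) at scale $i$. Thus $\|\Phi_X\|\leq g_D$, where $g_D=A$ for $D<r/2$ and $g_D=\varepsilon^D$ otherwise.

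The vector $1_{J_+}\Phi_X\psi_i$ is supported on the set $S_{X,i}$ of configurations with the impurity in $X\cap J_+$ whose spins outside $X\cup J_i$ agree with $\sigma$. We have $|S_{X,i}|\leq e^{\kappa D}e^{\kappa L_i}$. Since $s<1$, \eqref{eq:cut} implies
\begin{equation}\label{eq:expansion}
\|1_y\psi\|^s\leq\sum_{\xi'}\omega_j(\xi')\|1_yG_{J_+}\delta_{\xi'}\|^s,\qquad
\omega_j(\xi')=\sum_X\sum_{i=j}^k(g_{\diam X}\,p_i)^s1_{S_{X,i}}(\xi').
\end{equation}
The weights $\omega_j$ do not depend on $V$. Writing $x'$ for the position of the impurity in $\xi'$, we get from \eqref{eq:Z} that
\begin{equation}\label{eq:weights}
\sum_{\xi'}\omega_j(\xi')e^{b(x'-x)}\leq Z_je^{br}\sum_{D\geq1}De^{(\kappa+b)D}g_D^s\leq
\begin{cases}1/4&\text{if }j=0,\\ e^{3br}&\text{if }j\geq1.\end{cases}
\end{equation}
For $j=0$, we used that $r=0$ and that $\varepsilon$ is small in terms of $L_0$. For $j\geq1$, the sum over $D$ is at most $1+A^sr^2e^{(\kappa+b)r/2}\leq e^{br}$.

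\subsection*{Step 4: Taking expectations}
Let $j\geq1$. On $\mathcal E_j$, either $\mathcal R_{j-1}$ occurs or $J_{j-1}$ is not $(j-1)$-localizing. In the second case, the integers in $[x,x+r]$ are counted by $\beta(J)$ but not by $\beta(J_+)$. Every integer counted by $\beta(J_+)$ is counted by $\beta(J)$. Hence,
\[
1_{\mathcal E_j}e^{-4b\beta(J)}\leq\big(1_{\mathcal R_{j-1}}+e^{-4br}\big)e^{-4b\beta(J_+)}.
\]
The bracket has expectation at most $2e^{-4br}$ and is independent of the potential in $J_+$. For $j=0$, we simply use $\beta(J)\geq\beta(J_+)$.

The interval $J_+$ is shorter than $J$ and satisfies (L1) at scale $k$, so the induction hypothesis applies to each term in \eqref{eq:expansion}. (If $|J|=1$, only the case \eqref{eq:terminal} arises.) Combining \eqref{eq:res}, \eqref{eq:terminal}, and \eqref{eq:weights}, we find that $e^{b(y-x)}$ times the left side of \eqref{eq:fm} is at most
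\[
1+Z_0+\Big(\frac14+\sum_{j\geq1}2e^{-bL_{j-1}}\Big)e^{bL_0}\leq e^{bL_0}.\qedhere
\]
\end{proof}

\begin{theorem}[Induction on the scale]\label{thm:scale}
Let $k\geq0$ and $u\in\bZ$. With probability at least $1-\exp(-L_k^\tau)$, every interval $J\subseteq\Lambda\cap B(u,2L_k)$ with $\diam J\leq2L_k$ is $k$-localizing.
\end{theorem}

\begin{proof}
We describe the bad event in terms of rare local events and then count their arrangements.

\subsection*{Step 1: Exceptional intervals}
Write $L=L_k$, and let $\diam J\leq2L$. Let $\Omega_J\subset\bC$ be the $L^3$-neighborhood of the spectrum of $\sum_{y\in J}h_y$. It does not depend on $V$, has area at most $e^{2\kappa L}$, and contains the $2$-neighborhood of $\spec H^0_J$. For $k\geq1$, let
\[
F(J)=e^{-4b\beta(J)}\sum_{\substack{x,y\in J\\ y-x\geq L/8}}\int_{\Omega_J}\|1_y(H^0_J-z)^{-1}1_x\|^s\,d^2z .
\]
We bound the operator norm by the sum of the norms of the columns. If (L1) holds, Proposition \ref{prop:fm} then gives $\bE_VF(J)\leq e^{4\kappa L+bL_0-bL/8}\leq e^{-bL/10}$.

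Call $J$ \emph{$k$-exceptional} if (L2) fails, or if $k\geq1$, (L1) holds, and $F(J)>e^{-bL/20}$. For a fixed medium, this event depends only on the potential in $J$. By \eqref{eq:wegner2} and Markov's inequality,
\begin{equation}\label{eq:exceptional}
\bP_V(J\text{ is }k\text{-exceptional})\leq2e^{-2L}.
\end{equation}

We claim that $J$ is $k$-localizing if it satisfies (L1), is not $k$-exceptional, and, in case $k\geq1$, has $\beta(J)\leq L/200$. For $k=0$, this is Proposition \ref{prop:initial}. For $k\geq1$, each integral in $F(J)$ is at most $e^{-3bL/100}$. The integrand is subharmonic off the spectrum. For $z$ and $\delta$ as in Lemma \ref{lem:eigen}, the mean value inequality gives
\[
\|1_y(H^0_J-z)^{-1}1_x\|^s\leq(\pi\delta^2)^{-1}e^{-3bL/100}\leq e^{-bL/50}=e^{-2sML}.
\]
This is \eqref{eq:resolvent} for $y>x$. The case $y<x$ follows by taking adjoints, and Lemma \ref{lem:eigen} proves the claim.

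\subsection*{Step 2: Singular and bad blocks}
A \emph{$k$-block} is a set $I=\bZ\cap[iL_k,(i+1)L_k)$ with $i\in\bZ$. Let $I^*$ and $I^{**}$ be its neighborhoods of radii $3L_k$ and $4L_k$. They consist of seven and nine $k$-blocks, respectively. We call $I$ \emph{singular} if $I^*\cap\Lambda$ contains a $k$-exceptional interval or a defective interval of diameter at least $L_{k-1}/2$. Recursively, we call $I$ \emph{bad} if it is singular, or if the cardinalities of the bad $j$-blocks in $I^*$, taken over all $j<k$, add up to more than $L_k/200$.

We claim that the conclusion of the theorem holds if the $k$-block $I$ containing $u$ is not bad. Assume this for all lower scales, and let $J$ be as in the statement. An integer $v$ counted by $\beta(J)$ lies within $2L_{k-1}$ of $J$, and hence in $I^*$. By assumption, it belongs to a bad $j$-block with $j<k$, which must be contained in $I^*$. Thus $\beta(J)\leq L_k/200$, and Step 1 applies.

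\subsection*{Step 3: Probability of singular blocks}
Let $I_1,\dots,I_n$ be blocks of any scales such that the sets $I_i^*$ are disjoint. Then
\begin{equation}\label{eq:product}
\bP(I_1,\dots,I_n\text{ are all singular})\leq\prod_ie^{-|I_i|}.
\end{equation}
To see this, specify for each block an interval which makes it singular, and whether that interval is exceptional or defective. For a $k$-block, there are at most $2(7L_k)^2$ choices. Given the medium, the exceptional events are independent and obey \eqref{eq:exceptional}. We then apply Assumption \ref{ass:medium} to the defective intervals. Each of them contributes $\varepsilon^{\max(1,L_{k-1}/2)}\leq e^{-2L_k}$. Summing over the choices gives \eqref{eq:product}.

\subsection*{Step 4: Probability of bad blocks}
Let $\pi_k=\exp(-L_k^\tau)$. For every $k$-block $I$, we construct a non-random list of \emph{witnesses} with three properties:
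\begin{enumerate}[(a)]
\item Each witness $\mathcal W$ is a family of blocks $I'$ whose neighborhoods $(I')^*$ are disjoint subsets of $I^{**}$.
\item If $I$ is bad, then all members of some witness are singular.
\item The total weight $\sum_{\mathcal W}\prod_{I'\in\mathcal W}e^{-|I'|}$ is at most $\pi_k$.
\end{enumerate}
By \eqref{eq:product} and Step 2, this proves the theorem.

The first witness is $\{I\}$, and for $k=0$ there are no others. Let $k\geq1$, and suppose that $I$ is bad but not singular. The numbers $\theta_j=2^{-j-2}+2^{-(k-j)-1}$, $0\leq j<k$, have sum at most one. Hence, for some $j$, there are at least $\theta_jK^{k-j}/200$ bad $j$-blocks in $I^*$. Among them are
\[
N_j=\big\lceil\theta_jK^{k-j}/1800\big\rceil
\]
blocks whose neighborhoods of radius $4L_j$ are disjoint. These neighborhoods lie in $I^{**}$. For each $j$ and each choice of $N_j$ blocks of scale $j$ in $I^*$ with this disjointness property, we add to the list all unions of one witness from each block. Then (a) and (b) hold.

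Since $L_0$ is large, the weight added by scale $j$ is at most
\[
\binom{7K^{k-j}}{N_j}\pi_j^{N_j}\leq\big(10^5\,2^{j+2}\pi_j\big)^{N_j}\leq\pi_j^{N_j/2}.
\]
With $i=k-j$, the choice of $K$ gives
\[
\frac12N_jL_j^\tau\geq\frac1{7200}\Big(\frac{K^{1-\tau}}2\Big)^iL_k^\tau\geq2^iL_k^\tau .
\]
The total weight is therefore at most $e^{-L_k}+\sum_{i\geq1}\pi_k^{2^i}\leq\pi_k$.
\end{proof}

\section{Proof of the main theorems}

Both proofs construct an exactly conserved quantity as a limit of time averages in growing intervals.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $k$ with $L_k\leq L<L_{k+1}$, and let $\Lambda_j=\Lambda\cap B(u,L_j)$. By Theorem \ref{thm:scale}, $\Lambda_j$ is $j$-localizing for all $j\geq k$ outside an event of probability $2\exp(-L_k^\tau)$. This is at most $e^{-L^\zeta}$ if $L_*$ is large.

Let $\chi=1_{\Lambda\cap B(u,L_k/4)}$. Let $\chi_j^T$ and $\chi_j^\infty$ be its time averages under $H_{\Lambda_j}$, extended by zero outside $\Ran1_{\Lambda_j}$. The spins outside $\Lambda_j$ play no role in these averages. Thus, Lemma \ref{lem:average}, \eqref{eq:dim}, and (L2) give
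\[
\|\chi_j^T-\chi_j^\infty\|\leq3e^{-aL_j/5}\qquad\text{for }T\geq w_j^{-2}.
\]
Since $e^{itW}\chi e^{-itW}=(e^{itW}\chi)(e^{itW}\chi)^*$, we obtain from \eqref{eq:duhamel} that
\[
\|\chi^T_{j+1}-\chi^T_j\|\leq2Te^{-(M-1)L_j}.
\]
Taking $T=w_{j+1}^{-2}$ yields $\|\chi^\infty_{j+1}-\chi^\infty_j\|\leq7e^{-aL_j/5}$. For large $j$, we have $\Lambda_j=\Lambda$, and $\bar\chi=\chi_j^\infty$ commutes with $H$. Summation over $j\geq k$ gives $\|\bar\chi-\chi_k^\infty\|\leq e^{-aL_k/6}$.

We have $1_{\Lambda\setminus\Lambda_k}\chi^\infty_k=0$, while (L3) shows that $\|(1-\chi_k^\infty)1_u\|\leq|\Lambda_k|e^{-ML_k}$. Therefore, for $|f|\leq1$,
\[
\|1_{\Lambda\setminus\Lambda_k}f(H)1_u\|\leq\|1_{\Lambda\setminus\Lambda_k}\bar\chi\|+\|(1-\bar\chi)1_u\|\leq e^{-aL_k/7}\leq e^{-mL}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hubbard}]
By Proposition \ref{prop:basis}, the restriction of $\bH_\Lambda$ to $N_\dn=1$ has the form \eqref{eq:H} and satisfies Assumption \ref{ass:medium} for small $\gamma$. Hence, the preceding proof gives (i) outside an event of probability $2\exp(-(L/K)^\tau)$.

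For (ii), let $Q_j=\Lambda\cap B(u,2L_j)$. We consider the Hubbard Hamiltonian $\bH_{Q_j}$ on the sectors $N_\dn\leq1$, whose total dimension is at most $e^{2\kappa L_j}$. Let $O=n_{u\alpha}$, and let $O_j(t)$ be its evolution under $\bH_{Q_j}$. Let $\mathcal G_j$ be the following event, whose first two conditions refer to Proposition \ref{prop:basis} on the interval $Q_j$:
\begin{itemize}
\item $J=Q_j\cap B(u,L_j)$ is $j$-localizing,
\item there is no critical interval of diameter at least $L_j/16$,
\item $\osc(\bH_{Q_j},n_{u\alpha},w_j)\leq w_j^{1/4}$ for both $\alpha$.
\end{itemize}
By Theorem \ref{thm:scale}, Proposition \ref{prop:basis}(a), and Proposition \ref{prop:wegner} with $t=V_u^\alpha$, we have $\bP(\mathcal G_j^c)\leq2\exp(-L_j^\tau)$.

\subsection*{Step 1: A commutator bound}
Write $\epsilon_j=e^{-(M-1)L_j}$, and let $C$ denote constants depending only on $U$. We claim that, on $\mathcal G_j$,
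\begin{equation}\label{eq:commutator}
\|[c_{v\alpha'},O_j(t)]\|\leq C(1+t^2)\epsilon_j\qquad\text{for }v=u\pm2L_j\in Q_j,\ \alpha'\in\{\up,\dn\}.
\end{equation}
We use the modes $d_p$ and the truncations $c_{x,r}$ and $n_{x,r}$ from the appendix, with $r=L_j/8$. By Proposition \ref{prop:basis}(b), replacing $c_{x\up}$ or $n_{x\up}$ by its truncation changes it by at most $\epsilon_j$.

Call an operator \emph{$J$-local} if it vanishes on $N_\dn=0$, conserves both particle numbers, has the form $1_J(\cdot)1_J$, and acts trivially on the modes outside $J$. Such operators commute with $c_{v\dn}$ and with $c_{v,r}$. Let $R$ be $J$-local with $R=1_SR1_S$, where $S=J\cap B(u,2r)$. By Proposition \ref{prop:basis}(c), no defective interval has diameter at least $L_j/2$, so \eqref{eq:duhamel} applies with $J'=Q_j$. It shows that the evolution of $R$ up to time $t$ is within $2|t|\epsilon_j\|R\|$ of the $J$-local operator $e^{itH_J}Re^{-itH_J}$. Taking $R=1_u$ proves \eqref{eq:commutator} for $\alpha=\dn$.

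For $\alpha=\up$, we may replace $O$ by $n_{u,r}$. Let $O^0(t)$ be the evolution of $n_{u,r}$ under $\sum_ph_p$. It involves only the modes in $B(u,r)$, and it commutes with $c_{v\dn}$ and $c_{v,r}$. By Duhamel's formula, the full evolution of $n_{u,r}$ equals
\[
O^0(t)+i\int_0^te^{i(t-t')\bH_{Q_j}}\Big(U\sum_x1_x[n_{x\up},O^0(t')]\Big)e^{-i(t-t')\bH_{Q_j}}\,dt'.
\]
Replacing each $n_{x\up}$ by $n_{x,r}$ changes the bracket by at most $C\epsilon_j$ and removes all terms with $|x-u|>2r$. What remains is an operator $R$ of the type just considered, with $\|R\|\leq2|U|$. This proves \eqref{eq:commutator}.

\subsection*{Step 2: Convergence of the time averages}
The only terms of $\bH_{Q_{j+1}}-\bH_{Q_j}$ which fail to commute with $O_j(t)$ are the hopping terms across the boundary of $Q_j$. By \eqref{eq:commutator} and Duhamel's formula,
\[
\|O_{j+1}(t)-O_j(t)\|\leq C(1+|t|)^3\epsilon_j .
\]
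Let $\bar O_j$ be the infinite time average of $O_j(t)$. On $\mathcal G_j\cap\mathcal G_{j+1}$, Lemma \ref{lem:average} with $T=w_{j+1}^{-2}$ gives $\|\bar O_{j+1}-\bar O_j\|\leq7e^{-aL_j/5}$, as before. Thus, outside an event of probability $3\exp(-L_k^\tau)$,
\begin{equation}\label{eq:liom}
\|\bar n_{u\alpha}-\bar O_k\|\leq e^{-aL_k/6}.
\end{equation}
Choosing $k$ with $2L_k\leq L<2L_{k+1}$ proves (ii). For large $L_*$, the exceptional events for (i) and (ii) have total probability at most $e^{-L^\zeta}$.

\subsection*{Step 3: Proof of \eqref{eq:frozen}}
Fix $k$. At $\gamma=0$, the operator $\bH_{Q_k}$ commutes with $n_{u\alpha}$. Its spectra on the range and on the kernel of $n_{u\alpha}$ are almost surely disjoint, since $V^\alpha_u$ translates only the first. Hence, a spectral projection of $\bH_{Q_k}$ converges to $n_{u\alpha}$ as $\gamma\to0$, and so does $\bar O_k$. Up to translation, there are finitely many pairs $(Q_k,u)$. Therefore, $\bE\|\bar O_k-n_{u\alpha}\|\to0$ uniformly in $\Lambda$ and $u$. Since
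\[
\sup_t\|n_{u\alpha}(t)-n_{u\alpha}\|\leq2\|\bar n_{u\alpha}-n_{u\alpha}\|,
\]
the claim follows from \eqref{eq:liom} by letting $k\to\infty$.
\end{proof}

\appendix
\section{The eigenbasis of the Anderson insulator}

Let $\fh$ be the one-particle Hamiltonian of the up-spin electrons on $\ell^2(\Lambda)$, with hopping $-\gamma$ and potential $V^\up$. We label its eigenvectors by sites, as is done by a different method in \cite{EK16}.

\begin{proposition}\label{prop:basis}
Let $U\in\bR$ and $\varepsilon\in(0,1)$, let $\gamma$ be small in terms of $U,\varepsilon,\rho$, and put $\eta=\gamma^{1/10}$. There are a real orthonormal eigenbasis $(\varphi_p)_{p\in\Lambda}$ of $\fh$ and a family of \emph{critical} intervals $Y\subseteq\Lambda$ of positive diameter, both determined by $V^\up$, with the following properties.
\begin{enumerate}[(a)]
\item The event that $Y$ is critical depends only on the potential within distance $\diam Y$ of $Y$, and it has probability at most $\eta^{\diam Y}$.
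\item If $r\geq1$ and no critical interval of diameter at least $r/2$ meets $B(x,r/2)$, then $\sum_{|p-x|\geq r}\varphi_p(x)^2\leq4\eta^r$.
\item On $N_\dn=1$, the operator $\bH_\Lambda$ has the form \eqref{eq:H} with $V=V^\dn$, $q_0=1$, $q=2$, and one spin for each $\varphi_p$. Every defective interval $X$ meets a critical interval of diameter at least $\diam X/4$, and Assumption \ref{ass:medium} holds with $A=|U|+1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Here, $C$ depends only on $\rho$.

\subsection*{Step 1: Critical intervals}
We use a two-box condition of the type introduced in \cite{DK89}. Let $x,y\in\Lambda$ have distance $D\geq1$, and let $\ell=\lceil D/2\rceil-1$. The boxes $\Lambda\cap B(x,\ell)$ and $\Lambda\cap B(y,\ell)$ are disjoint, and each has at most $D$ sites. Let $P_x(E)$ be the determinant of $\fh-E$ restricted to the first box, and let
\[
\Sigma_x=\{E\in\bR\colon|P_x(E)|\leq\gamma^{D/4}\}.
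\]
Define $\Sigma_y$ in the same way. We call the interval with endpoints $x,y$ critical if $\Sigma_x\cap\Sigma_y\neq\emptyset$.

Gaussian elimination writes $P_x(E)$ as a product with one factor for each site. Each factor is the potential at that site minus a function of the potentials to its left. Integrating from right to left gives $\bE|P_x(E)|^{-1/2}\leq C^D$, and hence $\bP(E\in\Sigma_x)\leq(C\gamma^{1/8})^D$ for every $E$. The sets $\Sigma_x$ and $\Sigma_y$ are independent, and each is a union of at most $D$ compact intervals. If they meet, then one contains a left endpoint of the other. This has probability at most $2D(C\gamma^{1/8})^D\leq\eta^D$, which proves (a).

\subsection*{Step 2: Decay of eigenvectors}
Let $\fh\varphi=E\varphi$, and extend $\varphi$ by zero outside $\Lambda$. If $E\notin\Sigma_x$, then Cramer's rule on the box around $x$ gives
\begin{equation}\label{eq:poisson}
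|\varphi(x)|\leq C^D\gamma^{\ell+1-D/4}\sum_\pm|\varphi(x\pm(\ell+1))|\leq\frac{\eta^D}4\sum_\pm|\varphi(x\pm(\ell+1))|.
\end{equation}
The same holds at $y$. Define the center of $\varphi$ as the leftmost maximum point of $|\varphi|$, and let $\Pi_y$ project onto the eigenvectors with center $y$. The eigenvalues of these vectors lie in $\Sigma_y$, since \eqref{eq:poisson} cannot hold at a maximum. If the interval between $x$ and $y$ is not critical, they all obey \eqref{eq:poisson} at $x$. Squaring and summing, we obtain in this case that
\begin{equation}\label{eq:centers}
\|\Pi_y\delta_x\|\leq\eta^{|x-y|}.
\end{equation}

\subsection*{Step 3: Labels}
Order the eigenvectors so that their centers are non-decreasing, and label them by the sites of $\Lambda$ in increasing order. For $u\in\Lambda$, the number of eigenvectors with center at most $u$ minus the number of sites at most $u$ equals
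\[
\sum_{y\leq u<x}\|\Pi_y\delta_x\|^2-\sum_{x\leq u<y}\|\Pi_y\delta_x\|^2 .
\]
Let $R\geq0$ be the largest diameter of a critical interval containing $u$ and $u+1$, or zero if there is none. In either sum, the $R$ values of $x$ nearest to the cut contribute at most one each. By \eqref{eq:centers}, the others contribute less than one in total. The difference is an integer, so its modulus is at most $R$. Apply this with $u=y-1$ and $u=y$. It shows that the label of an eigenvector with center $y$ differs from $y$ by at most the largest diameter of a critical interval containing $y$.

Under the hypothesis of (b), an eigenvector with label $|p-x|\geq r$ must therefore have its center $y$ at distance at least $r/2$ from $x$. The interval between $x$ and $y$ is then not critical, and (b) follows from \eqref{eq:centers}.

\subsection*{Step 4: The interaction}
Let $d_p=\sum_x\varphi_p(x)c_{x\up}$. The Jordan--Wigner transformation in these modes identifies the up-spin Fock space with $\bigotimes_{p\in\Lambda}\bC^2$. We take $h_p=E_pd_p^*d_p$, where $E_p$ is the eigenvalue of $\varphi_p$. For $r\geq0$, set
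\[
c_{x,r}=\sum_{|p-x|\leq r}\varphi_p(x)d_p,\qquad n_{x,r}=c_{x,r}^*c_{x,r},\qquad n_{x,-1}=0 .
\]
The operator $n_{x,r}$ acts only on the spins in $X=\Lambda\cap B(x,r)$. We include $U1_x(n_{x,r}-n_{x,r-1})$ in $\Phi_X$, and we include the hopping of the impurity between $x$ and $x+1$ in $\Phi_{\{x,x+1\}}$.

A non-zero interaction term has $r\leq\diam X\leq2r$, and there is at most one such term for each pair $(x,X)$. Since the projections $1_x$ are mutually orthogonal and $0\leq n_{x,r}\leq1$, it follows that $\|\Phi_X\|\leq|U|+1$. If $D=\diam X\geq1$ and $X$ meets no critical interval of diameter at least $D/4$, then (b) gives
\[
\|\Phi_X\|\leq4|U|\eta^{D/4}+\gamma1_{\{D=1\}}\leq\varepsilon^D .
\]

Finally, let $X_1,\dots,X_n$ be disjoint, and let their union $\mathcal X$ have $N$ sites. If all are defective, choose for each $X_i$ a critical interval of diameter at least $\diam X_i/4$ which meets it. Going through these intervals in order of decreasing diameter, select a maximal subfamily for which the neighborhoods in (a) are disjoint. Then each $X_i$ is contained in the $7\diam Y$-neighborhood of a selected $Y$. Hence, the selected diameters add up to at least $N/16$. By (a), independence, and a union bound over the possible subfamilies, the probability that all $X_i$ are defective is at most
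\[
\eta^{N/32}\prod_{Y\cap\mathcal X\neq\emptyset}\big(1+\eta^{\diam Y/2}\big)\leq\eta^{N/32}\exp\Big(N\sum_{D\geq1}(D+1)\eta^{D/2}\Big)\leq\varepsilon^N,
\]
where the product runs over intervals of positive diameter. This proves (c).
\end{proof}

\begin{thebibliography}{BMKAS22}

\bibitem[AM93]{AM93} M. Aizenman and S. Molchanov, Localization at large disorder and at extreme energies: an elementary derivation, \emph{Comm. Math. Phys.} 157 (1993).

\bibitem[ASFH01]{ASFH01} M. Aizenman, J. Schenker, R. Friedrich, and D. Hundertmark, Finite-volume fractional-moment criteria for Anderson localization, \emph{Comm. Math. Phys.} 224 (2001).

\bibitem[AW09]{AW09} M. Aizenman and S. Warzel, Localization bounds for multiparticle systems, \emph{Comm. Math. Phys.} 290 (2009).

\bibitem[AWe90]{AWe90} M. Aizenman and J. Wehr, Rounding effects of quenched randomness on first-order phase transitions, \emph{Comm. Math. Phys.} 130 (1990).

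\bibitem[BAA06]{BAA06} D. Basko, I. Aleiner, and B. Altshuler, Metal-insulator transition in a weakly interacting many-electron system with localized single-particle states, \emph{Ann. Phys.} 321 (2006).

\bibitem[BM20]{BM20} B. Bringmann and D. Mendelson, An eigensystem approach to Anderson localization for multi-particle systems, arXiv preprint (2020).

\bibitem[BMKAS22]{BMKAS22} P. Brighi, A. Michailidis, K. Kirova, D. Abanin, and M. Serbyn, Localization of a mobile impurity interacting with an Anderson insulator, \emph{Phys. Rev. B} 105 (2022).

\bibitem[C12]{C12} V. Chulaevsky, On resonances in disordered multi-particle systems, \emph{C. R. Math. Acad. Sci. Paris} 350 (2012).

\bibitem[CKVA15]{CKVA15} A. Chandran, I. Kim, G. Vidal, and D. Abanin, Constructing local integrals of motion in the many-body localized phase, \emph{Phys. Rev. B} 91 (2015).

\bibitem[CS09]{CS09} V. Chulaevsky and Y. Suhov, Multi-particle Anderson localisation: induction on the number of particles, \emph{Math. Phys. Anal. Geom.} 12 (2009).

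\bibitem[DGHP24]{DGHP24} W. De Roeck, L. Giacomin, F. Huveneers, and O. Pro\'sniak, Absence of normal heat conduction in strongly disordered interacting quantum chains, arXiv preprint (2024).

\bibitem[DH17]{DH17} W. De Roeck and F. Huveneers, Stability and instability towards delocalization in many-body localization systems, \emph{Phys. Rev. B} 95 (2017).

\bibitem[DH25]{DH25} W. De Roeck and A. Hannani, Many-body localization and Poisson statistics in the quantum sun model, arXiv preprint (2025).

\bibitem[DK89]{DK89} H. von Dreifus and A. Klein, A new proof of localization in the Anderson tight binding model, \emph{Comm. Math. Phys.} 124 (1989).

\bibitem[EK16]{EK16} A. Elgart and A. Klein, An eigensystem approach to Anderson localization, \emph{J. Funct. Anal.} 271 (2016).

\bibitem[EK26]{EK26} A. Elgart and A. Klein, Many-body localization for the random XXZ spin chain in fixed energy intervals, arXiv:2602.01441.

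\bibitem[H26]{H26} F. Huveneers, Many-body localization: an introduction for mathematicians, arXiv:2609.39462.

\bibitem[I16]{I16} J. Imbrie, On many-body localization for quantum spin chains, \emph{J. Stat. Phys.} 163 (2016).

\bibitem[KPBAF21]{KPBAF21} U. Krause, T. Pellegrin, P. Brouwer, D. Abanin, and M. Filippone, Nucleation of ergodicity by a single mobile impurity in supercooled insulators, \emph{Phys. Rev. Lett.} 126 (2021).

\bibitem[MS18]{MS18} R. Mavi and J. Schenker, Localization in the disordered Holstein model, \emph{Comm. Math. Phys.} 364 (2018).

\bibitem[N15]{N15} R. Nandkishore, Many-body localization proximity effect, \emph{Phys. Rev. B} 92 (2015).

\bibitem[SCLZ23]{SCLZ23} P. Sierant, T. Chanda, M. Lewenstein, and J. Zakrzewski, Slow dynamics of a mobile impurity interacting with an Anderson insulator, \emph{Phys. Rev. B} 107 (2023).

\bibitem[W81]{W81} F. Wegner, Bounds on the density of states in disordered systems, \emph{Z. Phys. B} 44 (1981).

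\end{thebibliography}
\end{document}
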